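# Beyond 2^{O(n/k)}: depth-three lower bounds for constant bottom fan-in

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathrm{Size}_3^k(f)$ be the least number of $k$-CNFs whose disjunction is $f$. For constant $k\ge 3$, the best lower bounds for polynomial-time functions have had the form $2^{cn/k}$, with $c$ bounded, since the work of Paturi, Pudlák, Saks and Zane. We show that the inverse trace function requires size $2^{\Omega(n\log\log\log k/k)}$ for every large constant $k$, and for all larger $k$ up to $n^{1/3}$. The proof approximates an arbitrary $k$-CNF by a number-on-the-forehead protocol in which the players' inputs are sparse error patterns. We also show that dense $k$-CNFs need not contain large affine subspaces, answering a question of Gurumukhani, Kleber, Paturi, Rosin and Talebanfard.

## 1. Introduction

### Previous results

Paturi, Pudlák and Zane [PPZ] proved the tight bound $\Omega(2^{n/k})$ for Parity. Paturi, Pudlák, Saks and Zane [PPSZ] proved $2^{(\pi^2/6-o_k(1))n/k}$ for membership in suitable codes. Near-maximal bounds are known for $k=2$ [PSZ]. For $k=2$ the complexity of Inner Product is also known up to polynomial factors [GGM, GKPRT]. The paper [GKPRT] records [PPSZ] as the state of the art for $k\ge3$, and studies Inner Product as a step towards stronger bounds.

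In 2026 the square-root barrier for *unbounded* bottom fan-in was broken by OpenAI [O]. The bound was improved by Chukhin [C], and then to $2^{\Omega(\sqrt{n\log n})}$ by Li and Zhong [LZ]. These arguments restrict a $k$-CNF to about $bn/k$ variables and take a union bound over the resulting CNFs of width $b$. The union bound costs at least about $\log n$ bits per remaining variable, and the hard function supplies only $O(n)$ random bits. The method therefore needs $k\gg\log n$; see the hypotheses of [LZ, Proposition 4.3]. To our knowledge, no bound beyond $2^{O(n/k)}$ was known for a polynomial-time function and large constant $k$.

### New results

Identify $\{0,1\}^n$ with $\mathbb F_{2^n}$ using any basis, and put
$$f_n(x)=\operatorname{Tr}(x^{-1}),\qquad g(x)=(-1)^{f_n(x)},\qquad 0^{-1}=0 .$$
A representation of the field can be found in deterministic polynomial time [Sh], so $(f_n)$ is in P.

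**Theorem 1.** *There are absolute constants $c>0$ and $k_0$ such that, for $k_0\le k\le n^{1/3}$, every $k$-CNF $F:\{0,1\}^n\to\{0,1\}$ satisfies*
$$\bigl|\mathbb E_x\, g(x)F(x)\bigr|\le \exp\Bigl(-c\,\frac{n\ln\ln\ln k}{k}\Bigr).$$
*Consequently $\mathrm{Size}_3^k(f_n)$ and $\mathrm{Size}_3^k(\neg f_n)$ are both $2^{\Omega(n\log\log\log k/k)}$.*

The consequence holds because $f_n$ is balanced, and a CNF contained in one level set of $f_n$ has density $|\mathbb E\,gF|$. In particular, for every $C$ there is a constant $k$ such that this one function requires size $2^{Cn/k}$. The gain is asymptotic in $k$: the constants are poor, and the bound is far from $2^{n-o(n)}$.

The authors of [GKPRT] ask whether every $k$-CNF with exponentially many solutions accepts an affine subspace of linear dimension. That would make every good affine disperser hard. The answer is no, and being an affine disperser does not imply any bound beyond $2^{O(n/k)}$.

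**Theorem 2.** *Fix $k\ge5$, and let $n$ be a large multiple of $k$.*

*(a) Some $k$-CNF has at least $2^n3^{-3n/k}=2^{\Omega(n)}$ solutions and accepts no affine subspace of dimension $400k^3$.*

*(b) Some function with $\mathrm{Size}_3^k\le 3^{3n/k}$ is nonconstant on every affine subspace of dimension $400k^3+k\lceil3\log_2n\rceil$.*

### Idea of the proof

Write the input as $x=z+\sum_bR_b$, where each $R_b$ is a random set of about $w=\varepsilon n/k$ coordinates. Player $b$ sees everything except $R_b$. So he sees $x$ with errors in unknown positions, and these positions carry about $w\log k$ bits of entropy.

For every $M$, we show that the players can evaluate any $k$-CNF, in a signed sense, with error $e^{-\Omega(Mw)}$ and cost $O_M(w)$. The number of players also depends only on $M$. Once $\log k$ is large in terms of $M$, such a cheap protocol cannot correlate with $g$. There are three steps.

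1. Each player checks only the clauses that avoid a certain random set, and locates the errors that confuse him. These sets are nested. With overwhelming probability, some player in each nested family locates only a small fraction of his errors.
2. The clauses that nobody checks are cancelled by a signed expansion.
3. Each player can narrow the relevant terms of this expansion to a short list, so agreeing on a term is cheap. No CNF is ever described, which is why no factor $\log n$ appears.

The signed expansion and the charging in Lemma 3 adapt the restriction lemma of [O, C], as presented in [LZ, Lemma 3.1]. The use of inverse trace with Weil's bound is from [LZ]. The discrepancy estimate is that of Babai, Nisan and Szegedy [BNS]. The nesting is inspired by the coding lemma of [PPZ], and the use of sparse noise by Gallager's gap-to-capacity argument for LDPC codes [G].

## 2. Setup

We identify subsets of $[n]$ with their indicator vectors and add vectors modulo 2. A *$q$-random set* contains each coordinate independently with probability $q$. A clause *meets* a set if one of its variables lies in the set, and *misses* it otherwise.

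Fix $F=C_1\wedge\dots\wedge C_N$ with distinct, non-tautological clauses, so $N\le(2n+1)^k$. Put
$$\varepsilon=e^{-43},\quad p=\varepsilon/k,\quad w=pn,\quad \ell=\lceil w/10\rceil,$$
$$M=\lfloor\tfrac14\ln\ln\ln k\rfloor,\quad T=\lceil e^{3M}\rceil+1,\quad B=TM .$$
We assume that $k$ is sufficiently large. Uniformly for $n\ge k^3$, we have $\ln(N+2)=o(w)$ and $B=o(\ln\ln k)$.

Let $x$ be uniform in $\{0,1\}^n$. Independently, for each $b=(i,m)\in[T]\times[M]$, choose a $p$-random set $R_b$. We call it a *block* of *colour* $i$. Define
$$J_i=\bigcup_{m}R_{i,m},\qquad L_{i,m}=\bigcup_{m'>m}R_{i,m'},\qquad u_b=x+R_b .$$
A given clause misses $J_i$ with probability at least $(1-p)^{Mk}\ge e^{-M}$.

Split $[n]$ into two fixed halves, of sizes $\lfloor n/2\rfloor$ and $\lceil n/2\rceil$. A block is *regular* if it has between $w/4$ and $2w$ elements in each half. By Chernoff bounds, a block is irregular with probability at most $4e^{-w/20}$.

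## 3. Chains

A point *violates* $\Gamma\subseteq[N]$ if it violates $C_s$ for every $s\in\Gamma$. We call $\Gamma$ a *chain* if some point violates it.

Given a chain $\Gamma$, the *residual clause* $D_s$ is $C_s$ restricted by the partial assignment that falsifies all $C_j$ with $j\in\Gamma$ and $j<s$. It is either the constant true or a possibly empty subclause of $C_s$. It depends only on $\Gamma\cap[s-1]$. A point that violates $\Gamma$ violates $D_s$ exactly when it violates $C_s$.

A set $J$ *shields* $(x,\Gamma)$ *up to time $d$* if every $D_s$ with $s\le d$ that $x$ violates meets $J$.

**Lemma 3.** *Let $I_1,\dots,I_t$ be independent random sets, each with independent coordinates. Suppose each clause meets all of them with probability at most $h<1$. Let $\mathcal C(x)$ be the set of chains $\Gamma\subseteq[d]$ such that $x$ violates $\Gamma$ and every $I_j$ shields $(x,\Gamma)$ up to time $d$. Let $\lambda>0$.*

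*(a) If $\lambda h\le1-h$, then $\mathbb E\sum_{\Gamma\in\mathcal C(x)}\lambda^{|\Gamma|}\le1$ for every fixed $x$.*

*(b) Let $x$ be uniform and $U$ be $q$-random, independently of each other and of the $I_j$. Put $\mathcal C(x,U)=\bigcup_{A\subseteq U}\mathcal C(x+A)$. If $\lambda h(1-q)^{-2k}\le1-h$, then $\mathbb E\sum_{\Gamma\in\mathcal C(x,U)}\lambda^{|\Gamma|}\le1$.*

*Proof.* We prove both parts together, taking $U=\emptyset$ and $x$ fixed in (a). We use induction on $d$, over all lists of clauses. For $d=0$ the sum is 1.

Let $V$ be the set of variables of $C_1$. Let $Z$ be the corresponding sum for the list $C_2,\dots,C_d$. Let $Z^0$ be the value of $Z$ after we delete $V$ from $U$ and from every $I_j$, and overwrite $x$ on $V$ so that it violates $C_1$. Define two events:

- $E$: the set $U$ misses $V$, the point $x$ violates $C_1$, and some $I_j$ misses $V$.
- $E'$: every literal of $C_1$ outside $U$ is false at $x$, and every $I_j$ meets $V$.

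Both events depend only on the coordinates in $V$, so both are independent of $Z^0$.

Chains containing 1 contribute $\lambda\mathbf 1_{E'}Z^0$. Chains not containing 1 contribute at most $Z$, and contribute nothing on $E$. On $E$, the modification defining $Z^0$ only shrinks the sets $I_j$, so $Z\ge Z^0$. The whole sum is therefore at most
$$Z-\mathbf 1_EZ^0+\lambda\mathbf 1_{E'}Z^0,$$
and it suffices to show that $\lambda\Pr[E']\le\Pr[E]$.

In (a), either both events are empty, or $\Pr[E']\le h$ and $\Pr[E]\ge1-h$. In (b),
$$\Pr[E']\le h\Bigl(\frac{1+q}2\Bigr)^{|V|},\qquad \Pr[E]\ge(1-h)\Bigl(\frac{1-q}2\Bigr)^{|V|},$$
and $(1+q)/(1-q)\le(1-q)^{-2}$. ∎

Write $\mathcal C_i^d$ for these families when the shielding sets are the $T-1$ sets $J_{i'}$ with $i'\ne i$. We may then take $h=\exp(-e^{2M})$ and $\lambda=e^M$. For $U=J_i$ we have $(1-q)^{-2k}\le e^{2M}$. Lemma 3 gives
$$\mathbb E\sum_{\Gamma\in\mathcal C_i^d(x)}e^{M|\Gamma|}\le1\quad\text{for every fixed }x,\tag{1}$$
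$$\mathbb E\,|\mathcal C_i^d(x,J_i)|\le1\quad\text{for uniform }x.\tag{2}$$
For fixed $x$, the family $\mathcal C_i^d(x)$ is independent of the blocks of colour $i$.

Now let $I$ be a union of at most $M$ independent $p$-random sets. Part (a), with $t=1$, $h=1-e^{-M}$ and $\lambda=e^{-M}$, gives for every fixed $x$
$$\mathbb E\,\#\{\Gamma\subseteq[d]:|\Gamma|\le\ell,\ x\text{ violates }\Gamma,\ I\text{ shields }(x,\Gamma)\text{ up to time }d\}\le e^{M\ell}.\tag{3}$$

## 4. A signed approximation of $F$

### The checker

The procedure $\mathrm{Check}(u,L,\Gamma;R)$ receives a point $u$, a set $L$ and a chain $\Gamma$. It has a membership oracle for $R$. It maintains the set $S$ of elements of $R$ found so far, initially empty. For $s=1,\dots,N$ it performs the following *step $s$*.

1. It *inspects* $D_s$ if $s\in\Gamma$, or if $D_s$ misses $L\cup S$ and $u$ violates $D_s$. Otherwise it goes on to the next step.
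2. To inspect $D_s$, it queries the not yet queried variables of $D_s$ in increasing order. As soon as $|S|=\ell$, it halts and *retires*.
3. If $D_s$ misses $L\cup S$ after the inspection, it halts and *rejects*.

If it completes step $N$ without halting, it *finishes*. We use three properties.

**(P1)** The run does not depend on the values of $u$ on $L$. Its first $d$ steps depend on $\Gamma$ only through $\Gamma\cap[d]$.

**(P2)** If $|\Gamma|\le\ell$, the run makes at most $2\ell k$ queries. Indeed, an inspection with $s\notin\Gamma$ either finds a new element or rejects, so there are at most $\ell$ such inspections.

**(P3)** Suppose $u=x+R$, the point $x$ violates $\Gamma\cap[s]$, and the run reaches step $s$. Then it rejects at step $s$ if and only if $x$ violates $D_s$ and $D_s$ misses $L\cup R$.

To prove (P3), first suppose that $D_s$ misses $L\cup R$. Then $u$ and $x$ agree on its variables, so it is inspected exactly when $x$ violates it. Such an inspection finds nothing and rejects. If instead $D_s$ meets $L\cup R$, then it meets $L\cup S$ after any completed inspection, so the run does not reject.

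For each regular block $b$, *player $b$* runs $\mathrm{Check}(u_b,L_b,\Gamma;R_b)$. The players of irregular blocks count as retired from time 0.

### The expansion

Fix $x$ and the blocks. A *node* is a pair $(d,\Gamma)$ with $0\le d\le N$ and $\Gamma\subseteq[d]$, such that $x$ violates $\Gamma$ and no player rejects in the first $d$ steps. The nodes form a tree with root $(0,\emptyset)$, in which the parent of $(d,\Gamma)$ is $(d-1,\Gamma\cap[d-1])$. Give the node $(d,\Gamma)$ the value
$$(-1)^{|\Gamma|}\prod_{s>d}C_s(x).$$
The root has value $F(x)$.

For $1\le d\le N$, the value of a node $(d-1,\Gamma)$ is the sum of the values of its children. If $x$ satisfies $C_d$, then by (P3) the only child is $(d,\Gamma)$, and it has the same value. If $x$ violates $C_d$, the parent has value 0. In that case (P3) shows that $(d,\Gamma)$ and $(d,\Gamma\cup\{d\})$ are either both nodes or both not nodes, and their values are opposite.

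A node $(d,\Gamma)$ has *failed* if $|\Gamma|\ge\ell$, or if all $M$ players of some colour have retired by time $d$. A *first failure* is a failed node with no failed proper ancestor. A chain $\Gamma$ is *good* if $(N,\Gamma)$ is a node that has not failed. Put
$$\Phi=\sum_{\Gamma\text{ good}}(-1)^{|\Gamma|}.$$
Expand the root, stopping at first failures. This shows that $|F(x)-\Phi|$ is at most the number of first failures.

If a node $(d,\Gamma)$ has no failed proper ancestor, then every colour has a player who reaches step $d$. By (P3), every $J_i$ shields $(x,\Gamma)$ up to time $d$. Hence
$$\Gamma\in\mathcal C_i^d(x)\quad\text{for every colour }i.\tag{4}$$
This also holds trivially for $d=0$.

The next lemma is the main step.

**Lemma 4.** $\mathbb E\,|F(x)-\Phi|\le e^{-Mw/7000}$.

*Proof.* Fix $d$. By (1) and (4), the expected number of first failures at time $d$ with $|\Gamma|\ge\ell$ is at most $e^{-M\ell}$.

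Now fix a colour $i$. We count first failures $(d,\Gamma)$ with $|\Gamma|<\ell$ in which all players of colour $i$ have retired. Write $R_m=R_{i,m}$ and $L_m=L_{i,m}$.

For a chain $\Gamma\subseteq[d]$ with $|\Gamma|<\ell$, let $\mathcal D_m$ be the set of points $u$ for which $\mathrm{Check}(u,L_m,\Gamma;R_m)$ retires by time $d$. Call the index $m$

- *near* if $R_m$ is irregular, or if $x+A\in\mathcal D_m$ for some $A\subseteq R_m$ with $|A|\le\ell/2$;
- *far* if it is not near and $x+R_m\in\mathcal D_m$.

If all players of colour $i$ have retired, then every index is near or far. So at least $M/2$ indices are near, or at least $M/2$ are far.

*Many near indices.* Here we use the randomness of the positions. Fix $x$, $\Gamma$ and $R_{m+1},\dots,R_M$. Fix $A$ with $|A|\le\ell/2$, and condition on $A\subseteq R_m$. To retire on the fixed input $x+A$, the checker must find at least $\ell/2$ elements outside $A$. It makes at most $2\ell k$ queries, and the answers outside $A$ are independent and positive with probability $p$. So it retires with probability at most
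$$\binom{2\ell k}{\lceil\ell/2\rceil}p^{\lceil\ell/2\rceil}\le(4e\varepsilon)^{\ell/2}\le e^{-2w}.$$
We have $\sum_A\Pr[A\subseteq R_m]\le(1+p)^n\le e^w$. Thus $m$ is near with conditional probability at most $e^{-w}+4e^{-w/20}\le5e^{-w/20}$.

Whether $m$ is near is determined by $R_m,\dots,R_M$. Expose the blocks in decreasing order of $m$. For fixed $x$ and $\Gamma$, the probability that at least $M/2$ indices are near is then at most $2^M(5e^{-w/20})^{M/2}$. For fixed $x$, this event is independent of the event $\Gamma\in\mathcal C_i^d(x)$. Summing over $\Gamma$ and using (1) and (4), the expected number of first failures of this kind obeys the same bound.

*Many far indices.* Here we use the randomness of the values. Fix all the blocks, and fix $x$ outside $J_i$. This determines the family $\mathcal C_i^d(x,J_i)$, which by (4) contains every chain we have to count. Fix one such chain $\Gamma$.

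The sets $R_m^*=R_m\setminus L_m$ partition $J_i$. Expose $x$ on $R_1^*,R_2^*,\dots,R_M^*$ in this order. By (P1), whether $m$ is far does not depend on the values of $x$ on $L_m$. It is therefore determined once $R_m^*$ has been exposed.

Condition on the values exposed before $R_m^*$. Let $D\subseteq\{0,1\}^{R_m^*}$ be the set of patterns on $R_m^*$ that give a point of $\mathcal D_m$. Let $D'$ be the set of patterns at Hamming distance more than $\ell/2$ from $D$. If $m$ is far, then $r=|R_m^*|\le4w$, the pattern of $x$ lies in $D'$, and the complementary pattern lies in $D$. The conditional probability of this is at most the smaller of the densities of $D$ and $D'$.

We may assume that both sets are nonempty. Let $\mu$ be the mean distance of a uniform pattern from $D$. Either $\mu\ge\ell/4$ or $\ell/2-\mu\ge\ell/4$. By the bounded differences inequality, one of the two densities is at most
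$$\exp\bigl(-2(\ell/4)^2/r\bigr)\le e^{-w/3200}.$$
So at least $M/2$ indices are far with probability at most $2^Me^{-Mw/6400}$. By (2), the expected number of first failures of this kind obeys the same bound.

Summing over $d$ and $i$, the expected number of first failures is at most
$$(N+1)\Bigl(e^{-M\ell}+T2^M(5e^{-w/20})^{M/2}+T2^Me^{-Mw/6400}\Bigr)\le e^{-Mw/7000}.\qquad∎$$

## 5. Each player has a short list of chains

A run has *outcome* $(d,S)$ if it finds exactly the set $S$, and either it retires at step $d$, or it finishes and $d=N+1$.

For a block $b$, a time $d\in[N+1]$ and a set $S$, let $\mathcal L_b(d,S)$ be the set of chains $\Gamma\subseteq[d]$ with $|\Gamma|<\ell$ such that

- $\mathrm{Check}(u_b,L_b,\Gamma;S)$ has outcome $(d,S)$, and
- $u_b+S$ violates $\Gamma\setminus\{d\}$.

Let $Q_b(\Gamma,S)$ be the set of variables queried in this run. The oracle here is $S$ rather than $R_b$. So, given their arguments, $\mathcal L_b$ and $Q_b$ depend only on $u_b$ and $L_b$.

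A *record* consists of a set $\mathcal R$ of block indices and a pair $(d_b,S_b)$ for each $b\in\mathcal R$, with $|S_b|\le\ell$. We require that every colour has some $b\in\mathcal R$ with $d_b=N+1$.

**Lemma 5.** *A chain $\Gamma$ is good if and only if there is a record in which $\mathcal R$ is the set of regular blocks and, for every $b\in\mathcal R$,*
$$S_b\subseteq R_b,\qquad\Gamma\cap[d_b]\in\mathcal L_b(d_b,S_b),\qquad(R_b\setminus S_b)\cap Q_b(\Gamma\cap[d_b],S_b)=\emptyset.\tag{5}$$
*This record is unique.*

*Proof.* If $\Gamma$ is good, take the actual outcomes. The oracle $S_b$ answers the queries of player $b$ as $R_b$ does. On the queried variables, $u_b+S_b$ agrees with $x$. These include all variables of the clauses indexed by $\Gamma\cap[d_b-1]$. So (5) holds.

Conversely, (5) forces the runs with oracles $R_b$ and $S_b$ to coincide. So $(d_b,S_b)$ is the actual outcome, which gives uniqueness. Moreover, nobody rejects, and each colour has a player who finishes. Condition (5) for a player who finishes shows that $|\Gamma|<\ell$ and that $x$ violates $\Gamma$. ∎

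Put $K=e^{4Mw}$. Define $\Phi'$ like $\Phi$, but sum only over the good chains whose record has $|\mathcal L_b(d_b,S_b)|\le K$ for all $b\in\mathcal R$.

**Lemma 6.** $\mathbb E\,|\Phi-\Phi'|\le Be^{-Mw}$.

*Proof.* Fix $b$ and $d$. If $\Gamma\in\mathcal L_b(d,S)$, then $x'=u_b+S$ violates $\Gamma\setminus\{d\}$. By (P3), the set $L_b\cup S$ shields $(x',\Gamma\setminus\{d\})$ up to time $d-1$.

The random variables $u_b$, $L_b$ and $R_b$ are independent, and $u_b$ is uniform. If $S$ is a fresh $p$-random set, then $x'$ is independent of $L_b\cup S$. Hence (3) gives $\mathbb E|\mathcal L_b(d,S)|\le2e^{M\ell}$. It follows that
$$\mathbb E\sum_d\sum_{S\subseteq R_b}|\mathcal L_b(d,S)|=\sum_d\sum_Sp^{|S|}\,\mathbb E|\mathcal L_b(d,S)|\le(N+1)(1-p)^{-n}\,2e^{M\ell}\le e^{3Mw}.$$

Let $O_b$ be the event that $|\mathcal L_b(d,S)|>K$ for some $d$ and some $S\subseteq R_b$. By Markov's inequality, $\Pr[O_b]\le e^{-Mw}$. If $b$ has colour $i$, then $O_b$ depends only on $x$ and the blocks of colour $i$. So, given $x$, it is independent of $\mathcal C_i^N(x)$. By (4) and (1),
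$$\mathbb E|\Phi-\Phi'|\le\sum_{b=(i,m)}\mathbb E\bigl[\mathbf 1_{O_b}\,|\mathcal C_i^N(x)|\bigr]\le Be^{-Mw}.\qquad∎$$

## 6. Proof of Theorem 1

We use two standard results.

**Weil's bound for rational functions** ([MM]; see also [LZ, Lemma 4.1]). For distinct $a_1,\dots,a_r\in\mathbb F_{2^n}$ with $r\ge1$, the sum of $(-1)^{\operatorname{Tr}(\sum_j1/(z+a_j))}$ over $z\notin\{a_1,\dots,a_r\}$ has absolute value at most $2r\,2^{n/2}$. Restoring the $r$ poles gives
$$\Bigl|\mathbb E_z\prod_{j=1}^rg(z+a_j)\Bigr|\le3r\,2^{-n/2}.\tag{6}$$

**The box inequality** ([BNS]; it follows from $t$ applications of Cauchy–Schwarz). Let $Y=(Y_1,\dots,Y_t)$ have independent coordinates, and let $Y^0,Y^1$ be independent copies of $Y$. Suppose each $\varphi_\alpha(Y)\in[-1,1]$ does not depend on $Y_\alpha$. Then, for every real function $G$,
$$\Bigl|\mathbb E\,G(Y)\prod_{\alpha=1}^t\varphi_\alpha(Y)\Bigr|^{2^t}\le\mathbb E\prod_{\omega\in\{0,1\}^t}G(Y_1^{\omega_1},\dots,Y_t^{\omega_t}).$$

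**Lemma 7.** *Let $z,Y_1,\dots,Y_t$ be independent random vectors in $\{0,1\}^n$. Suppose $z$ is uniform and each $Y_\alpha$ takes every value with probability at most $\eta$. Suppose each $\varphi_\alpha(z,Y)\in[-1,1]$ does not depend on $Y_\alpha$. Then*
$$\Bigl|\mathbb E\,g\Bigl(z+\sum_\alpha Y_\alpha\Bigr)\prod_\alpha\varphi_\alpha\Bigr|\le\bigl(2^t(\eta+3\cdot2^{-n/2})\bigr)^{1/2^t}.$$

*Proof.* Apply the box inequality for each $z$, and then Jensen's inequality. The $2^t$-th power of the left side is at most $\mathbb E\prod_\omega g(z+\sum_\alpha Y_\alpha^{\omega_\alpha})$. The $t$ differences $Y_\alpha^0+Y_\alpha^1$ are linearly dependent with probability at most $2^t\eta$. When they are linearly independent, the $2^t$ shifts are distinct and (6) applies. ∎

**Lemma 8.** $|\mathbb E\,g(x)\Phi'|\le e^{-Mw}$.

*Proof.* Put $z=x+\sum_bR_b$. Then $z$ is uniform and independent of the blocks, and we regard everything as a function of $z$ and the blocks. In these variables, neither $u_b=z+\sum_{b'\ne b}R_{b'}$ nor $L_b$ depends on $R_b$.

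*Step 1: fix the record.* By Lemma 5, $\Phi'$ is a sum over records and chains. There are at most $(N+2)^B$ choices of $\mathcal R$ and $(d_b)$. For the sets $S_b$ we use the identity
$$\mathbb E\sum_{S\subseteq R}\psi(S,R\setminus S)=\sum_S\Bigl(\frac p{1-p}\Bigr)^{|S|}\,\mathbb E\bigl[\mathbf 1_{R'\cap S=\emptyset}\,\psi(S,R')\bigr],$$
which holds for any function $\psi$ and $p$-random sets $R,R'$. Its weights sum to $(1-p)^{-n}\le e^{2w}$.

So, at the cost of a factor $(N+2)^Be^{2wB}$, we may fix the record and write $R_b=S_b\cup R_b'$ for $b\in\mathcal R$, where the $R_b'$ are independent $p$-random sets. We also condition on the blocks outside $\mathcal R$.

Let $Y_{b,0}$ and $Y_{b,1}$ be the intersections of $R_b'$ with the two halves of $[n]$. These are $t=2|\mathcal R|$ independent variables, with $2\le t\le2B$. The conditions that $R_b'$ is disjoint from $S_b$ and that $R_b$ is regular form a product $\chi$ of indicators, each depending on a single $Y_\alpha$. It remains to bound
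$$\mathbb E\Bigl[g\Bigl(z+v+\sum_\alpha Y_\alpha\Bigr)\,\chi\,\Psi\Bigr],\qquad\Psi=\sum_\Gamma(-1)^{|\Gamma|}\prod_{\alpha=(b,j)}a_\alpha(\Gamma\cap[d_b]).\tag{7}$$
Here $v$ is a fixed vector, and $a_{b,j}(\Gamma')$ is the indicator of
$$\Gamma'\in\mathcal L_b(d_b,S_b),\qquad|\mathcal L_b(d_b,S_b)|\le K,\qquad Y_{b,1-j}\cap Q_b(\Gamma',S_b)=\emptyset .$$
The function $a_\alpha(\Gamma')$ does not depend on $Y_\alpha$. For each value of $(z,Y)$, it is nonzero for at most $K$ chains $\Gamma'$.

*Step 2: decouple the sum over chains.* Choose $\alpha_0=(b_0,0)$ with $d_{b_0}=N+1$. For each $\alpha\ne\alpha_0$ and each chain $\Gamma'$, choose an independent uniform sign $\xi_\alpha(\Gamma')$. Put
$$A_\alpha=\sum_{\Gamma'}\xi_\alpha(\Gamma')\,a_\alpha(\Gamma')\qquad(\alpha\ne\alpha_0),$$
$$A_{\alpha_0}=\sum_\Gamma(-1)^{|\Gamma|}a_{\alpha_0}(\Gamma)\prod_{\alpha=(b,j)\ne\alpha_0}\xi_\alpha(\Gamma\cap[d_b]).$$
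Then $\Psi=\mathbb E_\xi\prod_\alpha A_\alpha$. Each $A_\alpha$ has absolute value at most $K$ and does not depend on $Y_\alpha$.

*Step 3: apply Lemma 7.* If $\chi\ne0$, then every $|Y_\alpha|\ge w/4-\ell\ge w/8$. So we may condition each $Y_\alpha$ on $|Y_\alpha|\ge w/8$, which can only increase the absolute value of (7). Each of these events has probability at least $1/2$. After conditioning, each value of $Y_\alpha$ has probability at most $\eta=2k^{-w/8}$. Also $2^{-n/2}\le k^{-w/8}$.

A factor of $\chi$ that depends on $Y_\alpha$ can be absorbed into $A_{\alpha'}$ for any $\alpha'\ne\alpha$. Lemma 7 now bounds the absolute value of (7) by
$$K^{t}\bigl(5\cdot2^tk^{-w/8}\bigr)^{1/2^t}\le4K^{2B}k^{-w/(8\cdot4^B)}.$$
Including the cost of Step 1,
$$|\mathbb E\,g(x)\Phi'|\le4\exp\Bigl(11MBw-\frac{w\ln k}{8\cdot4^B}\Bigr)\le e^{-Mw}.$$
The last inequality holds because $B=o(\ln\ln k)$ gives $MB\,4^B=(\ln k)^{o(1)}$. ∎

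Lemmas 4, 6 and 8 give
$$|\mathbb E\,gF|\le e^{-Mw/7000}+(B+1)e^{-Mw}\le e^{-Mw/8000}.$$
Since $Mw=\varepsilon\lfloor\frac14\ln\ln\ln k\rfloor\,n/k$, this proves Theorem 1. ∎

## 7. Proof of Theorem 2

We use an LDPC code over $\mathbb F_3$, built as in [G]. Choose three independent uniform partitions of $[n]$ into parts of size $k$. Let $H$ be the $(3n/k)\times n$ incidence matrix of the parts, viewed over $\mathbb F_3$. Put $d_0=400k^3$.

**The code has distance more than $n/d_0$.** Consider the support of a nonzero kernel vector, of size $t\le n/d_0$. It meets no part in exactly one point, so in each partition it lies within $\lfloor t/2\rfloor$ parts. For a fixed $t$-set and one partition, this has probability at most
$$\binom{n/k}{\lfloor t/2\rfloor}\Bigl(\frac{tk}{2n}\Bigr)^t\le\Bigl(\frac{etk}{2n}\Bigr)^{t/2}.$$
The union bound over all such supports is at most
$$\sum_{1\le t\le n/d_0}\Bigl[\frac{en}t\Bigl(\frac{etk}{2n}\Bigr)^{3/2}\Bigr]^t\le\sum_{t\ge1}4^{-t}<1 .$$
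Fix $H$ with no nonzero kernel vector of weight at most $n/d_0$.

View $\{0,1\}^n$ as a subset of $\mathbb F_3^n$. Each fibre of $x\mapsto Hx$ on $\{0,1\}^n$ is defined by a $k$-CNF, and there are at most $3^{3n/k}$ fibres.

**Part (a).** Suppose a fibre contains an $\mathbb F_2$-affine subspace of dimension $d$. Parametrize it injectively by $x_i=\lambda_i(y)\oplus c_i$, where $y\in\mathbb F_2^d$ and the $\lambda_i$ are linear forms. In $\mathbb F_3$ we have $(-1)^{x_i}=1+x_i$. Writing $H_i$ for the columns of $H$, the vector
$$\sum_iH_i\,(-1)^{c_i}(-1)^{\lambda_i(y)}$$
is therefore independent of $y$.

The characters of $\mathbb F_2^d$ are linearly independent over $\mathbb F_3$. Hence $\sum_{i:\lambda_i=\lambda}(-1)^{c_i}H_i=0$ for every nonzero form $\lambda$. Each nonzero form that occurs among the $\lambda_i$ thus occurs more than $n/d_0$ times, so fewer than $d_0$ nonzero forms occur. They span the dual of $\mathbb F_2^d$, so $d<d_0$. The largest fibre proves (a).

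**Part (b).** We claim that $Hx$ takes at least $2^j$ values on every affine subspace $W$ of dimension at least $d_0+jk$. This is clear for $j=0$. For $j\ge1$, the argument for (a) shows that some row of $H$ takes two values on $W$. Fix the $k$ variables of that row in two ways that give these two values. We obtain two affine subspaces of dimension at least $d_0+(j-1)k$ with disjoint images, and the claim follows by induction.

Take $j=\lceil3\log_2n\rceil$ and a uniformly random function $\phi:\mathbb F_3^{3n/k}\to\{0,1\}$. Then $\phi(Hx)$ is constant on a given such $W$ with probability at most $2^{1-n^3}$. There are at most $2^{n(n+1)}$ affine subspaces, so some $\phi$ works for all of them. The function $\phi(Hx)$ is a disjunction of at most $3^{3n/k}$ fibres. ∎

## References

- [BNS] L. Babai, N. Nisan, M. Szegedy. Multiparty protocols, pseudorandom generators for logspace, and time-space trade-offs. *J. Comput. Syst. Sci.* 45 (1992).
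- [C] Chukhin. Preprint on constant-depth lower bounds for a trilinear function, 2026. Cited as described in [LZ].
- [G] R. Gallager. *Low-Density Parity-Check Codes.* MIT Press, 1963.
- [GGM] M. Göös, Z. Guan, T. Mosnoi. Depth-3 circuits for inner product. *Inf. Comput.* 300 (2024).
- [GKPRT] M. Gurumukhani, D. Kleber, R. Paturi, C. Rosin, N. Talebanfard. Optimal depth-three circuits for inner product. CCC 2026; arXiv:2601.04446.
- [LZ] X. Li, Y. Zhong. Short point lists for CNFs and stronger constant-depth circuit hardness. arXiv:2610.27127.
- [MM] C. Moreno, O. Moreno. Exponential sums and Goppa codes: I. *Proc. Amer. Math. Soc.* 111 (1991).
- [O] OpenAI. Manuscript on depth-three lower bounds beyond the square root, 2026. Cited as described in [LZ].
- [PPSZ] R. Paturi, P. Pudlák, M. Saks, F. Zane. An improved exponential-time algorithm for $k$-SAT. *J. ACM* 52 (2005).
- [PPZ] R. Paturi, P. Pudlák, F. Zane. Satisfiability coding lemma. *Chicago J. Theor. Comput. Sci.* (1999).
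- [PSZ] R. Paturi, M. Saks, F. Zane. Exponential lower bounds for depth three Boolean circuits. *Comput. Complexity* 9 (2000).
- [Sh] V. Shoup. New algorithms for finding irreducible polynomials over finite fields. *Math. Comp.* 54 (1990).
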